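# LYAPUNOV EXPONENTS OF THE DILUTE RANDOM LORENTZ GAS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find all Lyapunov exponents of the random Lorentz gas at small fixed density, in every dimension, including the constant that follows the leading logarithm. The scatterers are either Poisson balls or hard spheres in equilibrium. This proves predictions of van Beijeren, Dorfman, Latz and de Wijn. In dimension three, with high probability, the two positive exponents differ by $2\log 2-1+o(1)$ times the collision frequency. No ergodicity or transience of the motion is assumed.

## 1. Introduction and main results

Suppose that $\omega$ is a random locally finite subset of $\mathbf R^d$, $d\ge2$, and that a ball of radius $a$, called a scatterer, is centered at each of its points. A particle moves with unit speed outside the scatterers and reflects specularly from them. This is the random Lorentz gas. We allow two laws for $\omega$, each with a parameter $z>0$.

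**(P)** $\omega$ is a Poisson process of intensity $z$. The scatterers may overlap.

**(H)** $\omega$ is a translation invariant hard sphere Gibbs process with activity $z$. That is, for every bounded Borel set $A$, given $\omega\setminus A$, the set $\omega\cap A$ is a Poisson process of intensity $z$ on $A$, conditioned to create no overlap of scatterers.

We condition the origin to be uncovered and start the particle there, in a uniformly distributed direction. The resulting probability and expectation are $\mathbf P$ and $\mathbf E$. Let $V$ be the volume of the unit ball in $\mathbf R^{d-1}$, and put
$$\nu=Vza^{d-1},\qquad \varepsilon=\nu a .$$
At low density, $\nu$ is the collision frequency and $\varepsilon$ is the ratio of the radius to the mean free path. In case (H) the number density of scatterers is $z(1+O(\varepsilon))$, so it may replace $z$ in the theorems below.

The linearized flow on variations orthogonal to the velocity is symplectic and has dimension $2(d-1)$. Its Lyapunov exponents are $\lambda_1\ge\dots\ge\lambda_{d-1}\ge0$ and their negatives. They exist a.s., and we treat them as random variables. Euler's constant is denoted $\gamma$.

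**Theorem 1.1.** *Let $d=3$, so that $\nu=\pi za^2$ and $\varepsilon=\pi za^3$. There is $c>0$ such that for all small $\varepsilon$, with probability at least $1-\varepsilon^c$,*
$$\lambda_1=\nu\Big(\log\frac2\varepsilon-\gamma+\log2-\frac12+\delta_1\Big),\qquad
\lambda_2=\nu\Big(\log\frac2\varepsilon-\gamma-\log2+\frac12+\delta_2\Big),$$
*where $|\delta_1|,|\delta_2|\le\varepsilon^c$. For every $d\ge3$, the probability that $\lambda_1>\dots>\lambda_{d-1}>0$ tends to $1$ as $\varepsilon\to0$.*

The leading term $\nu\log(1/\varepsilon)$ goes back to Krylov [K]. Van Beijeren and Dorfman [BD] obtained the next term in the plane from kinetic theory. The formulas in Theorem 1.1 were predicted by Latz, van Beijeren and Dorfman [LBD, BLD] and tested numerically by Dellago and Posch [DP]. De Wijn and van Beijeren [WB] extended the calculation to all dimensions. These derivations assume that successive collisions are independent, and to our knowledge their conclusions have not been proved.

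Rigorous small-scatterer asymptotics are available for periodic configurations, mainly for the sum of the positive exponents; see [Ch, BZ]. For Poisson scatterers, independence of collisions is known in the Boltzmann–Grad limit [G, Sp, BBS], and for $d=3$ up to times that grow like a power of $1/\varepsilon$ [LT]. A Lyapunov exponent, however, is defined by letting time go to infinity with $\varepsilon$ fixed.

Theorem 1.1 is a consequence of a formula that holds in all dimensions. Let $S\in(0,1)$ be a random variable such that $S^2>u$ with probability $(1-u)^{(d-1)/2}$. Let $B_k$ be independent of $S$, with the beta distribution of parameters $k/2$ and $(d-1-k)/2$. Here $B_0=0$ and $B_{d-1}=1$. Define
$$\Lambda_k=\mathrm E\Big[(k-2)\log S+\tfrac12\log\big(S^4+(1-S^4)B_k\big)\Big],\qquad 0\le k\le d-1. \tag{1.1}$$
Note that $\Lambda_0=0$.

**Theorem 1.2.** *There are $C,c,\varepsilon_0>0$, depending only on $d$, such that in both cases (P) and (H), for $\varepsilon\le\varepsilon_0$ and $1\le k\le d-1$,*
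$$\mathbf E\,\Big|\frac{\lambda_k}{\nu}-\Big(\log\frac2\varepsilon-\gamma+\Lambda_k-\Lambda_{k-1}\Big)\Big|\le C\varepsilon^c. \tag{1.2}$$

The terms in (1.2) have a simple meaning. Consider a narrow beam that travels a distance $\tau/\nu$ and hits a scatterer with impact vector $ab$, where $|b|<1$. Angular deviations within the beam are multiplied by approximately $(2\tau/\varepsilon)K(b)$, where
$$K(b)=s\,(I+s^{-2}bb^T),\qquad s=\sqrt{1-|b|^2}, \tag{1.3}$$
acts on the hyperplane orthogonal to the velocity. If $\tau$ is a standard exponential variable, the scalar factor contributes $\log(2/\varepsilon)-\gamma$. If $b$ is uniform in the unit ball, $\Lambda_k$ is the mean logarithm of the factor by which $K(b)$ expands $k$-dimensional volume. For independent isotropic matrices these means are the partial sums of the exponents [N]. Thus (1.2) is the value obtained when collisions are treated as independent.

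The difficulty lies with the individual exponents for $d\ge3$. The growth of $(d-1)$-dimensional volume is essentially a sum of local quantities. The growth of $k$-dimensional volume depends on the position of a $k$-plane, which is a function of the entire past. Finite time limit theorems give only upper bounds for it, and Lyapunov exponents can drop under arbitrarily small perturbations of a matrix product [Bo]. One cannot assume that the next scatterer is independent of the past, because the particle may have explored its neighborhood long ago.

We use the randomness of the initial direction instead. We change this direction so slightly that the particle hits the same first $m$ scatterers but leaves the last one turned by a random angle of order $\varepsilon^{1/2}$. Uniformly in $m$, this hardly changes the law of the trajectory or the $k$-plane it carries. On the other hand, a cone of aperture $\varepsilon^{1/2}$ contains many possible next scatterers. The next collision is therefore averaged by a law of large numbers, whether or not these scatterers were seen before. Averaging along a wave front is a classical device for dispersing billiards [SC], and our control of the $k$-plane is a version of the domination, or fiber bunching, condition of [BGV].

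Section 2 evaluates the constants $\Lambda_k$, deduces Theorem 1.1 and states two questions. Section 3 contains the deterministic estimates. The probabilistic estimates and the proof of Theorem 1.2 are in Section 4.

## 2. Examples and open problems

For a linear map $A$ and a $k$-dimensional subspace $\Pi$, let $J(A,\Pi)$ be the factor by which $A$ multiplies $k$-dimensional volume on $\Pi$. Let $P_\Pi$ be the orthogonal projection onto $\Pi$. The matrix $K(b)$ has eigenvalue $1/s$ in the direction of $b$ and eigenvalue $s$ in the orthogonal directions. Hence
$$\log J(K(b),\Pi)=k\log s+\tfrac12\log\big(1+(1+s^2)s^{-4}|P_\Pi b|^2\big). \tag{2.1}$$

**Proposition 2.1.** *If $b$ is uniform in the unit ball of $\mathbf R^{d-1}$, then $\mathrm E\log J(K(b),\Pi)=\Lambda_k$ for every $k$-dimensional $\Pi$. The differences $\Lambda_k-\Lambda_{k-1}$ are strictly decreasing in $k$.*

**Proof.** The pair $(s,|P_\Pi b|^2/|b|^2)$ has the law of $(S,B_k)$, so the first claim follows from (2.1).

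Let $e_1,\dots,e_{d-1}$ be a uniform orthonormal basis independent of $K=K(b)$, and let $L_k$ be the span of $Ke_1,\dots,Ke_k$. Then
$$\Lambda_k-\Lambda_{k-1}=\mathrm E\log\operatorname{dist}(Ke_k,L_{k-1})=\mathrm E\log\operatorname{dist}(Ke_{k+1},L_{k-1}).$$
The last distance is at least $\operatorname{dist}(Ke_{k+1},L_k)$. Equality holds only if the projections of $Ke_k$ and $Ke_{k+1}$ onto $L_{k-1}^\perp$ are orthogonal. Since $K^2$ is a scalar plus a positive multiple of $bb^T$, their inner product is a positive multiple of $(b\cdot e_k)(b\cdot e_{k+1})$. This is a.s. nonzero. $\square$

**Proposition 2.2.** *We have*
$$\Lambda_{d-1}=\frac{3-d}{2}\int_0^1\frac{1-(1-u)^{(d-1)/2}}{u}\,du .$$
*If $d=2$ then $\Lambda_1=1-\log2$. If $d=3$ then $\Lambda_1=\log2-\frac12$ and $\Lambda_2=0$.*

**Proof.** By (1.1), $\Lambda_{d-1}=(d-3)\,\mathrm E\log S$, and the integral equals $-\mathrm E\log S^2$. For $d=2$ its value is $2-2\log2$.

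For $d=3$, $S^2$ is uniform on $(0,1)$ and $B_1=\cos^2\phi$ with $\phi$ a uniform angle. The mean of $\frac12\log(\cos^2\phi+S^4\sin^2\phi)$ over $\phi$ is $\log((1+S^2)/2)$. Therefore
$$\Lambda_1=\tfrac12+\int_0^1\log\frac{1+u}2\,du=\log2-\tfrac12. \qquad\square$$

In the plane, Theorem 1.2 thus gives $\lambda_1=2za\,(1-\gamma-\log(2za^2)+o(1))$ in probability, which is the formula of [BD].

**Proof of Theorem 1.1.** Apply Markov's inequality to (1.2), decrease $c$, and use Propositions 2.1 and 2.2. $\square$

Our argument does not answer the following questions.

**Problem 2.3.** *In case (H), are the exponents a.s. constant for small $\varepsilon$?*

**Problem 2.4.** *What is the next term in the expansion of $\mathbf E\lambda_k$?* The exponent $c$ produced by our proof is small, and we make no attempt to optimize it.

## 3. Analysis of wave fronts

*Notation.* We choose the unit of length so that $\nu=1$. Then $a=\varepsilon$ and $z=1/(V\varepsilon^{d-1})$. The *mass* of a set is $z$ times its volume. A ball of radius $2\varepsilon$ has mass at most $C\varepsilon$. The positive constants $C,c$ depend only on $d$ and may change from line to line, and $\varepsilon$ is always small enough in terms of $d$. We put $r=\varepsilon^{1/2}$.

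In this section $\omega$ is fixed, and the trajectory starts at a point $q_0$ on the boundary of a scatterer. Collision $j$ occurs at $q_j=o_j+\varepsilon x_j$, where $o_j\in\omega$ and $|x_j|=1$. The outgoing direction is $v_j$, and $s_j=v_j\cdot x_j$.

*Flight $j$* is the segment from $q_j$ to $q_{j+1}$. Its length is $\tau_j$, and we write $T_m=\tau_0+\dots+\tau_{m-1}$. Its impact vector $b_j$ is the projection of $x_{j+1}$ onto $v_j^\perp$, so $s_{j+1}^2=1-|b_j|^2$. Define $\rho_j$ by letting $\varepsilon(1+\rho_j)$ be the distance from the flight to $\omega\setminus\{o_j,o_{j+1}\}$. The flight is *regular* if $\tau_j$ is finite and $\tau_j,s_j,s_{j+1},\rho_j$ are positive. In that case we put
$$\beta_j=2+\tau_j+\tau_j^{-1}+s_j^{-1}+s_{j+1}^{-1}+\rho_j^{-1}.$$

Let $K_j=K(b_j)$, acting on $v_j^\perp$. Let $R_j:v_j^\perp\to v_{j+1}^\perp$ be the restriction of the reflection $I-2x_{j+1}x_{j+1}^T$. A variation of flight $j$ is a pair $(\xi,\eta)\in v_j^\perp\times v_j^\perp$, where $\xi$ is the transversal displacement at $q_j$ and $\eta$ is the variation of $v_j$. By the standard formula for the derivative of a billiard flow [SC], the corresponding variation of flight $j+1$ is
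$$\mathcal D_j(\xi,\eta)=\Big(R_j(\xi+\tau_j\eta),\ R_j\big(\eta+2\varepsilon^{-1}K_j(\xi+\tau_j\eta)\big)\Big). \tag{3.1}$$

We follow the wave front obtained by varying $v_0$ while $q_0$ stays fixed. Set $Y_0=0$ and
$$Z_j=Y_j+\tau_jI,\qquad H_j=\varepsilon Z_j^{-1}+2K_j,\qquad G_j=\varepsilon^{-1}R_jH_jZ_j,\qquad Y_{j+1}=\varepsilon R_jH_j^{-1}R_j^T. \tag{3.2}$$

**Lemma 3.1.** *Along regular flights, if $\xi_0=0$ then $\xi_j=Y_j\eta_j$ and $\eta_{j+1}=G_j\eta_j$. The operators $Y_j$ are symmetric, $0\le Y_j\le\varepsilon/(2s_j)$, and*
$$\|Z_j^{\pm1}\|,\ \|H_j^{\pm1}\|\le2\beta_j,\qquad \|(\varepsilon G_j)^{\pm1}\|\le\beta_j^3,\qquad \|\varepsilon G_j-2\tau_jR_jK_j\|\le\varepsilon\beta_j^2. \tag{3.3}$$

**Proof.** The first claim follows from (3.1) by induction. If $0\le Y_j\le\varepsilon/(2s_j)$, then $\tau_j\le Z_j\le\beta_j$. Since $s_{j+1}\le K_j\le 1/s_{j+1}$, we get $2s_{j+1}\le H_j\le2\beta_j$. This gives the bound for $Y_{j+1}$ and the first two parts of (3.3). The last part follows from $\varepsilon G_j-2\tau_jR_jK_j=R_j(\varepsilon I+2K_jY_j)$. $\square$

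Fix $m\ge1$. Let $\mathcal R$ be the open set of directions $v_0$ for which the first $m$ flights are regular. The map $\Phi(v_0)=v_m$ is smooth on $\mathcal R$, with derivative
$$M_m=G_{m-1}\cdots G_0 .$$
Hence $\Phi$ is a local diffeomorphism. A *lift* of a path on the unit sphere is a continuous path in $\mathcal R$ that $\Phi$ maps onto it. A lift is determined by its starting point, and the centers $o_0,\dots,o_m$ are constant along it.

The next lemma is the main deterministic estimate. Its hypothesis allows arbitrarily bad flights, provided they are far enough in the past.

**Lemma 3.2.** *There is $\theta\in(0,1/10)$, depending only on $d$, with the following property. Suppose that $m\ge1$, $v_0\in\mathcal R$ and*
$$\beta_{m-l}\cdots\beta_{m-1}\le\varepsilon^{-\theta l},\qquad 1\le l\le m. \tag{3.4}$$
*Let $w$ be within spherical distance $r$ of $v_m$. Then the shortest geodesic from $v_m$ to $w$ has a lift $v_0(t)$, $0\le t\le1$, starting at $v_0$.*

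*Write all operators as matrices in orthonormal frames that are parallel along the curves $t\mapsto v_j(t)$, and mark values at $t=1$ with a prime. Then*
$$\|M_m'M_m^{-1}-I\|+|T_m'-T_m|+|x_m'-x_m|+|s_0'/s_0-1|\le\varepsilon^{1/3}. \tag{3.5}$$

**Proof.** Parametrize the geodesic with constant speed, and let a dot denote $d/dt$. Let $t_1>0$ be the supremum of those $t\le1$ for which the lift exists on $[0,t]$ and satisfies $\beta_j\le2\beta_j(0)$ there for all $j<m$. On $[0,t_1)$, (3.4) holds with $2\theta$ in place of $\theta$, because $\beta_j(0)\ge2$.

Call a quantity *$l$-small* if it is at most $\varepsilon^{l/2-C\theta l}$ on $[0,t_1)$, with $C$ independent of $\theta,l,m$. An $l$-small quantity remains $l$-small after multiplication by a constant, or by a fixed power of $\beta_{m-l}\cdots\beta_{m-1}$. Only finitely many constants $C$ will occur, and we choose $\theta$ so that $C\theta\le1/20$ for all of them. Throughout the proof, $j<m$ and $l=m-j$.

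*Step 1.* We have $|\dot v_m|\le r$ and $\dot v_i=G_i^{-1}\dot v_{i+1}$. By (3.3),
$$|\dot v_i|\le r\prod_{h=i}^{m-1}\varepsilon\beta_h^3 .$$
Since $r\varepsilon^{l-1}\le\varepsilon^{l/2}$, both $|\dot v_j|$ and $|\dot v_{j+1}|$ are $l$-small.

The vector $\dot q_i=\varepsilon\dot x_i$ is tangent to the scatterer, and its projection onto $v_i^\perp$ is $Y_i\dot v_i$. This projection shortens tangent vectors by a factor no smaller than $s_i$. Therefore $|\dot x_i|\le|\dot v_i|/s_i^2$, and $|\dot x_j|,|\dot x_{j+1}|$ are $l$-small.

It follows that the derivatives of $\tau_j,s_j,s_{j+1}$ and $b_j$ are $l$-small. So is the Lipschitz constant of $\rho_j$, because every point of flight $j$ moves with speed at most $\varepsilon(|\dot x_j|+|\dot x_{j+1}|)$. Hence the Lipschitz constant of $\beta_j$ is $l$-small, and
$$\beta_j(t)\le\beta_j(0)+1<2\beta_j(0).$$
The trajectory has a limit as $t\uparrow t_1$, and this bound shows that the limiting flights are regular. If $t_1<1$, the lift and the bounds $\beta_j\le2\beta_j(0)$ would extend beyond $t_1$. So $t_1=1$, and the lift exists on $[0,1]$.

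*Step 2.* The frames move with speeds at most $|\dot v_j|$ and $|\dot v_{j+1}|$. By Step 1,
$$\sigma_j:=|\dot\tau_j|+\|\dot K_j\|+\|\dot R_j\|$$
is $l$-small. Differentiating (3.2) and using (3.3), we obtain
$$\|\dot Y_{j+1}\|+\|\varepsilon\dot G_j\|\le\beta_j^C\big(\|\dot Y_j\|+\sigma_j\big). \tag{3.6}$$
As $Y_0=0$, iteration gives
$$\|\dot Y_j\|\le\sum_{i<j}\sigma_i\,(\beta_i\cdots\beta_{j-1})^C .$$
The $i$-th term is $(m-i)$-small, so the sum is $l$-small. By (3.6) and (3.3), $\|\dot G_jG_j^{-1}\|$ is $l$-small as well.

Put $A_j=G_{m-1}\cdots G_{j+1}$, with $A_{m-1}=I$. Then
$$\dot M_mM_m^{-1}=\sum_{j<m}A_j\,\dot G_jG_j^{-1}A_j^{-1}.$$
The powers of $\varepsilon$ in $A_j$ and $A_j^{-1}$ cancel, so that $\|A_j\|\,\|A_j^{-1}\|\le(\beta_{j+1}\cdots\beta_{m-1})^6$. The $j$-th term is therefore $l$-small, and
$$\|\dot M_mM_m^{-1}\|\le\sum_{l\ge1}\varepsilon^{9l/20}\le\varepsilon^{2/5}.$$
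By Step 1, the same bound holds for $|\dot T_m|$, $|\dot x_m|$ and $|\dot s_0|/s_0$. Integration over $[0,1]$ gives (3.5). $\square$

We fix this $\theta$ for the rest of the paper.

Consider a ray from a point $q$ in the direction $w$. The centers of the balls that do not contain $q$, and that the ray enters by time $t$, form the tube
$$U(q,w,t)=\big\{q+(\tau+\varepsilon\sqrt{1-|b|^2})\,w-\varepsilon b:\ 0<\tau\le t,\ b\in w^\perp,\ |b|<1\big\}.$$
In the coordinates $(\tau,b)$, mass is $d\tau\,db/V$. In particular, $U(q,w,t)$ has mass $t$.

When $q$ lies on a specified scatterer with center $o$, let $W(q,w)$ be the coordinates of the point of $\omega\setminus\{o\}$ in $U(q,w,\infty)$ with the smallest $\tau$. Thus $W(q_j,v_j)=(\tau_j,b_j)$.

**Lemma 3.3.** *Suppose that flight $j$ is regular and $\beta_j\le\varepsilon^{-\theta}$. If $q$ lies on the same scatterer as $q_j$ and $|q-q_j|\le\varepsilon^{4/3}$, then $|W(q,v_j)-(\tau_j,b_j)|\le2\varepsilon^{1/3}$.*

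**Proof.** Let $b$ be the projection of $(q-o_{j+1})/\varepsilon$ onto $v_j^\perp$. Then $|b-b_j|\le\varepsilon^{1/3}$ and $1-|b|^2\ge\varepsilon^{2\theta}-2\varepsilon^{1/3}>0$. So the line through $q$ enters the scatterer at $o_{j+1}$ at time
$$\tau=(o_{j+1}-q)\cdot v_j-\varepsilon\sqrt{1-|b|^2}.$$
We have $|\tau-\tau_j|\le3\varepsilon^{4/3-\theta}$, and in particular $\tau>0$. The new segment stays within $4\varepsilon^{4/3-\theta}<\varepsilon\rho_j$ of flight $j$, so it meets no third scatterer. Hence $W(q,v_j)=(\tau,b)$. $\square$

## 4. Arguments based on stationarity

Let $\mathbf Q$ be the law of $\omega$. The first lemma collects the properties of $\mathbf Q$ that our estimates use.

**Lemma 4.1.** *(i) For each $n$, the $n$-th factorial moment measure of $\omega$ is at most $z^n$ times Lebesgue measure.*

*(ii) If $A$ is a bounded Borel set of mass $t$, the law of $\omega\cap A$ is within total variation distance $C\varepsilon t$ of the Poisson law of intensity $z$.*

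*(iii) For $t\ge1$, $\mathbf Q(\omega\cap U(q,w,t)=\emptyset)\le Ct^{-3}$.*

**Proof.** Only case (H) needs an argument.

(i) By the Georgii–Nguyen–Zessin formula [De], the density of the factorial moment measure at $n$ given points is $z^n$ times the probability that scatterers can be added at these points without overlap.

(ii) The distance is at most the probability that an independent Poisson process on $A$ has a point within $2\varepsilon$ of another of its points or of $\omega\setminus A$. By (i), the expected number of such points is at most $C\varepsilon t$.

(iii) Let $A=U(q,w,t)$. Let $t_0$ be the mass of the set of points of $A$ at distance more than $2\varepsilon$ from $\omega\setminus A$. Given $\omega\setminus A$, the probability that $A$ is empty is the reciprocal of the partition function in $A$. If $t_0\ge t/2$, the three-point term of the partition function is at least $t_0(t_0-C\varepsilon)^2/6\ge ct^3$.

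If $t_0<t/2$, the number $n$ of points of $\omega$ within $2\varepsilon$ of $A$ is at least $ct/\varepsilon$. This neighborhood of $A$ has mass at most $Ct$, so by (i) the mean of $2^n$ is at most $e^{Ct}$. Hence $\mathbf Q(t_0<t/2)\le e^{-t}$. $\square$

We next describe the system as seen from a typical collision. Take $\omega$ with law $\mathbf Q$. Independently, take $x_0$ uniform on the unit sphere and $v_0$ with density proportional to $(v_0\cdot x_0)_+$. Condition on the event that $\omega$ has no point within $\varepsilon$ of $q_0=\varepsilon x_0$ in case (P), or within $2\varepsilon$ of the origin in case (H). Then add a scatterer at $o_0=0$.

Call the resulting law $\mu$ and its expectation $\mathbf E_\mu$. The conditioning event has probability at least $1-C\varepsilon$. So the $\mu$-expectation of a nonnegative variable is at most twice its expectation without the conditioning.

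Let $\Theta$ be the map that runs the particle to its next collision and translates $o_1$ to the origin. The proof of Lemma 4.2 shows that it is defined $\mu$-a.s. We use two standard facts:

- $\Theta$ preserves $\mu$.
- The flow under $\mathbf P$ is the suspension of $(\Theta,\mu)$ with roof function $\tau_0$.

For fixed $\omega$, these facts express the invariance of the Liouville measure and of its boundary form $(v\cdot x)_+\,dq\,dv$; see [CFS, Chapter 6]. The law $\mu$ is the Palm version of the boundary measure, by the Mecke or Georgii–Nguyen–Zessin formula. The identities pass to Palm measures by the mass transport principle [LaT].

In particular, if $h\ge0$ is constant along trajectories, then
$$\mathbf Eh=\mathbf E_\mu[\tau_0h]/\mathbf E_\mu\tau_0. \tag{4.1}$$
Let $\mathcal G_m$ be the event (3.4).

**Lemma 4.2.** *(i) All flights are regular $\mu$-a.s. We have $\mathbf E_\mu\tau_0\ge c$, $\mathbf E_\mu\tau_0^2\le C$, and $\mu(\beta_0>y)\le Cy^{-1/2}$ for $y\ge1$.*

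*(ii) There is $c_1\in(0,1/3)$, depending only on $d$, such that for all $m\ge1$,*
$$\mu(\mathcal G_m^c)+\mu(\beta_0>\varepsilon^{-\theta})\le C\varepsilon^{c_1}.$$

**Proof.** (i) Let $0<u\le1\le t$. Lemma 4.1 gives $\mu(\tau_0>t)\le Ct^{-3}$ and $\mu(\tau_0\le u)\le2u$. These imply the moment bounds for $\tau_0$. Clearly $\mu(s_0\le u)\le Cu$. A tangential collision has probability zero by Lemma 4.1 (i).

Suppose that $\tau_0\le t$ and $\rho_0\le u$. Then there is a center $o_1\in U(q_0,v_0,t)$, and a second center whose distance from the segment determined by $o_1$ lies in $[\varepsilon,\varepsilon(1+u)]$. The latter condition defines a set of mass at most $Ctu$. By Lemma 4.1 (i), the probability of this event is at most $Ct^2u$. Taking $t=u^{-1/5}$ gives $\mu(\rho_0\le u)\le Cu^{3/5}$.

So the first flight is a.s. regular, and $\Theta$ is a.s. defined. By invariance, all flights are regular and $s_1$ has the law of $s_0$. The tail bound for $\beta_0$ follows.

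(ii) For a nonnegative stationary sequence $(f_j)$ and $y>0$, the maximal ergodic inequality applied to $f_j\mathbf 1_{\{f_j>y/2\}}$ gives
$$\mu\Big(\sup_{l\ge1}\frac1l\sum_{j<l}f_j>y\Big)\le\frac2y\,\mathbf E_\mu[f_0;\,f_0>y/2]. \tag{4.2}$$
The same inequality holds for the sequence read backwards. Take $f_j=\log\beta_j$ and $y=\theta\log(1/\varepsilon)$, and use (i). $\square$

Fix $k\in\{1,\dots,d-1\}$. We enlarge the state by a uniformly distributed $k$-dimensional subspace $\Pi_0\subset v_0^\perp$, and keep the notation $\mu$. The state is now $\zeta=(\omega,x_0,v_0,\Pi_0)$, and we put $\Pi_m=M_m\Pi_0$.

Given $\zeta$, choose $w$ uniformly in the spherical cap of radius $r$ around $v_m$. On $\mathcal G_m$, Lemma 3.2 provides a path $v_0(t)$. Define
$$\zeta'=(\omega,x_0,v_0(1),\Pi_0'),$$
where $\Pi_0'$ is the parallel transport of $\Pi_0$ along this path. Expectations below include the choice of $w$.

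**Lemma 4.3.** *For all $m\ge1$ and all bounded measurable $F$,*
$$\big|\mathbf E_\mu F(\zeta)-\mathbf E_\mu[F(\zeta');\mathcal G_m]\big|\le C\varepsilon^{c_1}\sup|F| .$$

**Proof.** Fix $\omega$ and $x_0$. Consider the pairs $(v_0,w)$ such that $w$ is within distance less than $r$ of $\Phi(v_0)$, and the geodesic from $\Phi(v_0)$ to $w$ has a lift starting at $v_0$. They form an open set. Let $v_0'$ be the endpoint of the lift, and put
$$\Psi(v_0,w)=(v_0',\Phi(v_0)).$$
Reversing the lift shows that $\Psi$ is an involution, so it is injective. Locally $v_0'=\Phi^{-1}(w)$ for a branch of the inverse. Hence the Jacobian of $\Psi$ has absolute value $|\det M_m/\det M_m'|$. On $\mathcal G_m$ this is $1+O(\varepsilon^{1/3})$, by (3.5).

The density of $(v_0,w)$ is a constant times $s_0$, on the set where $w$ is within $r$ of $\Phi(v_0)$. The map $\Psi$ preserves this distance. On $\mathcal G_m$ it changes $s_0$ by a factor $1+O(\varepsilon^{1/3})$. Finally, given $(v_0,w)$, the subspace $\Pi_0'$ is uniform, because parallel transport is an isometry.

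Therefore the measure $\mu'(\cdot)=\mu(\zeta'\in\cdot\,;\mathcal G_m)$ satisfies $\mu'\le(1+C\varepsilon^{1/3})\mu$. Its total mass is at least $1-C\varepsilon^{c_1}$, by Lemma 4.2 (ii). These two facts give the stated bound. $\square$

We now introduce the function that will be averaged over the cap. Let
$$p=k\Big(\log\frac2\varepsilon-\gamma\Big)+\Lambda_k .$$
For $\tau>0$, $b\in\mathbf R^d$ with $|b|<1$, and a $k$-dimensional subspace $\Pi\subset\mathbf R^d$, put $s=\sqrt{1-|b|^2}$ and
$$f(\tau,b,\Pi)=k\log\frac{2\tau s}{\varepsilon}+\frac12\log\big(1+(1+s^2)s^{-4}|P_\Pi b|^2\big)-p\tau .$$
The *Boltzmann law* in direction $w$ is the law of $(\tau,b)$ when $\tau$ is standard exponential and $b$ is independent and uniform in the unit ball of $w^\perp$. By Proposition 2.1, $f(\cdot,\cdot,\Pi)$ has mean zero under this law whenever $\Pi\subset w^\perp$.

Let
$$N=\varepsilon^{-\theta'},\qquad \theta'=\min\big(c_1/10,\ 1/(200d^2)\big).$$
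Define $g$ by the formula for $f$, with $\tau$ replaced by its nearest point in $[1/N,N]$ and $s$ replaced by $\max(s,1/N)$. Then $|g|\le N^2$, and $g$ is $N^5$-Lipschitz in $(\tau,b,P_\Pi)$. Moreover,
$$|f|+|g|\le C\log(1/\varepsilon)\,\big(1+\tau+|\log\tau|+|\log s|\big). \tag{4.3}$$
We have $f=g$ when $1/N\le\tau\le N$ and $s\ge1/N$. By (4.3) and the Cauchy–Schwarz inequality, the Boltzmann mean of $g(\cdot,\cdot,\Pi)$ is $O(\varepsilon^c)$ for $\Pi\subset w^\perp$.

Write $\langle\cdot\rangle$ for the average over $w$ in the cap of radius $r$ around $v_0$, and let
$$\mathcal A=\sup_{\Pi\subset v_0^\perp}\big|\big\langle g(W(q_0,w),\Pi)\big\rangle\big| .$$
Because of the supremum, a bound on $\mathcal A$ applies to a plane that depends on $\omega$ in an arbitrary way.

**Lemma 4.4.** *We have $\mathbf E_\mu\mathcal A\le C\varepsilon^c$.*

**Proof.** It suffices to fix $x_0,v_0$ and estimate the expectation under $\mathbf Q$.

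Let $w,w'$ lie in the cap, with $|w-w'|\ge\varepsilon^{3/4}$. A point common to $U(q_0,w,\infty)$ and $U(q_0,w',\infty)$ is within $\varepsilon$ of both rays. Its $\tau$-coordinate is therefore at most $C\varepsilon/|w-w'|$. So the intersection of the tubes has mass at most $C\varepsilon^{1/4}$.

In case (P), each of $W(q_0,w)$ and $W(q_0,w')$ has the Boltzmann law in its own direction. They become independent if, for one of the tubes, we resample the points in the intersection. Their joint law is thus within total variation distance $C\varepsilon^{1/4}$ of the product of the Boltzmann laws. The same holds in case (H): apply Lemma 4.1 (ii) to the union of the two tubes, truncated at $t=\varepsilon^{-1/4}$.

Fix $\Pi\subset v_0^\perp$, and let $\bar g(w)$ be the mean of $g(\cdot,\cdot,\Pi)$ under the Boltzmann law in direction $w$. The pairs with $|w-w'|<\varepsilon^{3/4}$ form a fraction at most $C\varepsilon^{1/4}$ of all pairs in the cap. Expanding the square, we find that
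$$\big\langle g(W(q_0,w),\Pi)-\bar g(w)\big\rangle$$
has second moment at most $CN^4\varepsilon^{1/4}$. A rotation by an angle at most $r$ carries $\Pi$ into $w^\perp$, so $|\bar g(w)|\le CN^5r+C\varepsilon^c$.

The set of possible $\Pi$ has an $N^{-6}$-net with at most $CN^{6d^2}$ elements. Summing the first absolute moments over this net and using the Lipschitz bound for $g$, we get
$$\mathbf E_\mu\mathcal A\le C\big(N^{6d^2+2}\varepsilon^{1/8}+N^{-1}+N^5r+\varepsilon^c\big).$$
By the choice of $\theta'$, every term is a positive power of $\varepsilon$. $\square$

The quantity we want to control is
$$\Xi_m=\log J(M_m,\Pi_0)-pT_m .$$
Its increments are $D_m=\Xi_{m+1}-\Xi_m=\log J(G_m,\Pi_m)-p\tau_m$. The next lemma says that they are nearly centered, uniformly in $m$.

**Lemma 4.5.** *Let $\psi:\mathbf R\to[-1,1]$ be $1$-Lipschitz. For all $m\ge1$,*
$$\mathbf E_\mu D_m^2\le C\log^2(1/\varepsilon),\qquad \big|\mathbf E_\mu[\psi(\Xi_m)D_m]\big|\le C\varepsilon^c .$$

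**Proof.** *Step 1.* By (3.3),
$$|D_m|\le C\log(1/\varepsilon)\,(1+\tau_m+\log\beta_m). \tag{4.4}$$
Stationarity and Lemma 4.2 (i) give the first claim.

On $\{\beta_m\le N\}$, the last bound in (3.3) and formula (2.1) give
$$|D_m-g(\tau_m,b_m,\Pi_m)|\le C\varepsilon N^4 .$$
On the complement, which has probability at most $CN^{-1/2}$, we use (4.3), (4.4) and the Cauchy–Schwarz inequality. Altogether,
$$\mathbf E_\mu|D_m-g(\tau_m,b_m,\Pi_m)|\le C\varepsilon^c .$$
It remains to estimate the expectation of
$$F(\zeta)=\psi(\Xi_m)\,g(\tau_m,b_m,\Pi_m).$$

*Step 2.* By Lemma 4.3, replacing $\mathbf E_\mu F(\zeta)$ by $\mathbf E_\mu[F(\zeta');\mathcal G_m]$ causes an error of at most $CN^2\varepsilon^{c_1}$. We mark quantities computed from $\zeta'$ with a prime. In particular, $v_m'=w$.

In the parallel frames of Lemma 3.2, $\Pi_0'$ and $\Pi_0$ have the same coordinates, and $M_m'=(I+\Delta)M_m$ with $\|\Delta\|\le\varepsilon^{1/3}$. The frames at $v_m$ and $w$ differ by a rotation of angle at most $r$. Together with the remaining bounds in (3.5), this shows that on $\mathcal G_m$,
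$$\|P_{\Pi_m'}-P_{\Pi_m}\|\le C\varepsilon^{1/3},\qquad |\Xi_m'-\Xi_m|\le N\varepsilon^{1/3},\qquad |q_m'-q_m|\le\varepsilon^{4/3}.$$

By Lemmas 4.2 (ii) and 4.3, the event $\mathcal G_m\cap\{\beta_m'>\varepsilon^{-\theta}\}$ has probability at most $C\varepsilon^{c_1}$. On the rest of $\mathcal G_m$, Lemma 3.3 applied to flight $m$ of $\zeta'$ gives
$$|(\tau_m',b_m')-W(q_m,w)|\le2\varepsilon^{1/3}.$$
Consequently,
$$\Big|\mathbf E_\mu F(\zeta)-\mathbf E_\mu\big[\psi(\Xi_m)\,g(W(q_m,w),\Pi_m);\,\mathcal G_m\big]\Big|\le CN^2\varepsilon^{c_1}+CN^5\varepsilon^{1/3}\le C\varepsilon^c .$$

*Step 3.* In the last expectation, $\Xi_m$, $q_m$, $\Pi_m$ and $\mathcal G_m$ do not depend on $w$. Integrating over $w$ first, we bound its absolute value by
$$\mathbf E_\mu[\mathcal A\circ\Theta^m]=\mathbf E_\mu\mathcal A .$$
Lemma 4.4 completes the proof. $\square$

**Proof of Theorem 1.2.** We first bound the growth of $\Xi_m$, then identify its growth rate, and finally pass from collisions to time.

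*Step 1.* Let $h(x)=\sqrt{\varepsilon^{-2}+x^2}$. Then $|h'|\le1$ and $0\le h''\le\varepsilon$. Taylor's formula and Lemma 4.5, with $\psi=h'$, give
$$\mathbf E_\mu h(\Xi_{m+1})-\mathbf E_\mu h(\Xi_m)\le C\varepsilon^c+C\varepsilon\log^2(1/\varepsilon),\qquad m\ge1.$$
Since $|x|\le h(x)$ and $\Xi_1$ is integrable,
$$\limsup_{m\to\infty}\frac1m\,\mathbf E_\mu|\Xi_m|\le C\varepsilon^c. \tag{4.5}$$

*Step 2.* The maps $\mathcal D_j$ in (3.1) are symplectic, and $\|\mathcal D_j^{\pm1}\|\le\beta_j^C/\varepsilon$. By Lemma 4.2, the multiplicative ergodic theorem [R] applies to $\mathcal D^{(m)}=\mathcal D_{m-1}\cdots\mathcal D_0$.

It states that $\big((\mathcal D^{(m)})^T\mathcal D^{(m)}\big)^{1/2m}$ converges a.s. The exponential growth rate of a vector is the logarithm of the largest eigenvalue of the limit in whose eigenspace the vector has a nonzero component. The corresponding statement holds for exterior powers.

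Let $e_1,\dots,e_{2d-2}$ be an orthonormal eigenbasis of the limit, in order of decreasing eigenvalues. The logarithms of the eigenvalues are $\chi_1\ge\dots\ge\chi_{d-1}\ge0$ and their negatives. Define
$$\bar\tau=\lim_m\frac{T_m}m,\qquad \bar\beta=\lim_m\frac1m\sum_{j<m}\log\beta_j .$$
These limits are conditional expectations given the invariant $\sigma$-field. In particular $0<\bar\tau<\infty$, and both limits have bounded second moments. We have
$$\lambda_i=\chi_i/\bar\tau,\qquad \chi_1\le\log(1/\varepsilon)+C\bar\beta. \tag{4.6}$$

Let $\mathcal E=\{\bar\beta\le\theta\log(1/\varepsilon)\}$. By (4.2), $\mu(\mathcal E^c)\le C\varepsilon^c$.

On $\mathcal E$, (3.3) shows that $\|M_m^{-1}\|$ decays exponentially, because $3\theta<1$. So every nonzero vector of $L=\{0\}\times v_0^\perp$ has a positive growth rate. Put $F_i=\operatorname{span}(e_{i+1},\dots,e_{2d-2})$. Vectors in $F_{d-1}$ have nonpositive growth rates, so $L$ is a complement of $F_{d-1}$. Hence $L\cap F_k$ has dimension $d-1-k$.

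The plane $\{0\}\times\Pi_0$ is uniform in $L$, so it a.s. meets $F_k$ only at the origin. Its $k$-vector therefore has a nonzero component along $e_1\wedge\dots\wedge e_k$, and its volume grows at the rate $\chi_1+\dots+\chi_k$.

By Lemma 3.1, the image of this plane is the graph of $Y_m$ over $\Pi_m$. Its volume factor differs from $J(M_m,\Pi_0)$ by a factor between $1$ and $\beta_m^k$. Since $m^{-1}\log\beta_m\to0$ a.s., we conclude that
$$\frac{\Xi_m}m\longrightarrow\chi_1+\dots+\chi_k-p\bar\tau\qquad\text{a.s. on }\mathcal E .$$
On $\mathcal E$ we apply Fatou's lemma and (4.5). On $\mathcal E^c$ we apply (4.6) and the Cauchy–Schwarz inequality. This yields
$$\mathbf E_\mu|\chi_1+\dots+\chi_k-p\bar\tau|\le C\varepsilon^c. \tag{4.7}$$

*Step 3.* The exponents are constant along trajectories, so in (4.1) we may replace the factor $\tau_0$ by its conditional expectation $\bar\tau$. By (4.6), (4.7) and Lemma 4.2 (i),
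$$\mathbf E\,|\lambda_1+\dots+\lambda_k-p|=\frac{\mathbf E_\mu|\chi_1+\dots+\chi_k-p\bar\tau|}{\mathbf E_\mu\tau_0}\le C\varepsilon^c .$$
Recall that $p=k(\log(2/\varepsilon)-\gamma)+\Lambda_k$. Subtracting the estimate for $k-1$ from the one for $k$, and restoring the unit of length, gives (1.2). $\square$
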